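\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\noindent{\bf Proof:}}{$\Box$\vspace{2ex}}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\PP{{\mathcal P}}
\def\JJ{{\mathcal J}}
\def\tC{{\widetilde C}}
\def\ts{{\tilde s}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\im}{im}

\title{Most hyperelliptic curves over $\Q$ have no nilpotent sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

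\begin{document}
\maketitle

\section{Introduction}

Our aim in this paper is to prove that, for most hyperelliptic curves over $\Q$, Grothendieck's section conjecture holds already for the two-step nilpotent pro-$2$ quotient of the fundamental group. We write a hyperelliptic curve of genus $g\geq2$ as
\begin{equation}\label{curve}
C:\ z^2=f(x,y)=f_0x^n+f_1x^{n-1}y+\cdots+f_ny^n,\qquad n=2g+2,
\end{equation}
where $f$ has integer coefficients and nonzero discriminant. All densities are taken with respect to the height $H(f)=\max|f_i|$.

Let $Y$ be a geometrically connected variety over a field $k$ of characteristic zero. Let $\Delta(Y)$ be the largest quotient of $\pi_1(Y_{\bar k})$ that is a pro-$2$ group of nilpotency class at most~$2$. The corresponding quotient $\Pi(Y)$ of $\pi_1(Y)$ lies in an exact sequence
\begin{equation}\label{seq}
1\to\Delta(Y)\to\Pi(Y)\to G_k\to1,
\end{equation}
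where $G_k$ is the absolute Galois group of $k$. We call a continuous splitting of (\ref{seq}) a {\it nilpotent section} of $Y$. Our main result is the following.

\begin{theorem}\label{main}
The lower density of hyperelliptic curves of genus $g$ over $\Q$ that have no nilpotent section tends to $1$ as $g\to\infty$.
\end{theorem}
The proof shows that this lower density is $1-O((\log g)^{-1/4})$.

A rational point of $C$ gives a section of $\pi_1(C)\to G_\Q$, and the section conjecture \cite{Gr} asserts that every section arises in this way up to conjugacy. Its pro-$2$ form makes the same assertion after the geometric fundamental group is replaced by its maximal pro-$2$ quotient. A section of either kind induces a nilpotent section, so we obtain:

\begin{corollary}\label{sc}
The section conjecture and its pro-$2$ form both hold for a set of hyperelliptic curves of genus $g$ over $\Q$ whose lower density tends to $1$ as $g\to\infty$.
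\end{corollary}

In every genus, more than $75\%$ of the curves (\ref{curve}) are {\it locally soluble}, that is, have a point over every completion of $\Q$ (see \cite{PS} and \cite[\S1]{BGW}). For these curves the obstruction in Theorem~\ref{main} is global:

\begin{corollary}\label{hasse}
For a proportion of locally soluble hyperelliptic curves of genus $g$ tending to $1$ as $g\to\infty$, the sequence $(\ref{seq})$ splits over every completion of $\Q$ but not over $\Q$.
\end{corollary}

The method also gives a result in each fixed genus.

\begin{theorem}\label{each}
For every $g\geq2$, a positive proportion of hyperelliptic curves of genus $g$ over $\Q$ are locally soluble and have no nilpotent section.
\end{theorem}

To prove these theorems, we attach to a nilpotent section a square class $\alpha$ in the algebra $K=\Q[x]/(f(x,1))=\Q[\theta]$. For a rational point, $\alpha$ is the class of $x-\theta y$ used by Cassels \cite{Ca}. By work of Wood \cite{Wo}, such a class gives an orbit of pairs of symmetric matrices, and Bhargava \cite{Bh} has counted the integral orbits of bounded height. He deduced that most of the curves (\ref{curve}) have no rational point. His deduction rests on the prime $2$: there are more than $2^n$ square classes in $K\otimes\Q_2$, and very few of them come from $2$-adic points.

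For a nilpotent section there is no $2$-adic point to appeal to. The count of orbits gives a nontrivial bound only if $\alpha$ can be confined to fewer than about $2^{n/2}$ classes over $\Q_2$, and this must now be done using the group $\Pi(C)$ alone. We show that the commutators in $\Delta(C)$ force $\alpha$ to satisfy a quadratic equation for each Galois-stable directed graph on the roots of $f$ in which all degrees are even. The graphs lying inside the individual $2$-adic factors of $f$ supply about $n/2$ equations, which only brings us to the threshold. The graphs joining two different factors supply $\gg(\log n)^2$ more, and these decide the matter. Since the margin is so small, we must prove that the equations are very nearly independent on average. This is the main work of the paper.

Curves without sections were found by Stix \cite{St1}, using an obstruction at one $p$-adic place. Harari and Szamuely \cite{HS}, with an appendix by Flynn, found locally soluble examples of genus $2$ with split Jacobian, using the abelianized fundamental group. A recent preprint of OpenAI \cite{OAI} announces a proof of the section conjecture over $p$-adic fields. Together with \cite[Thm.~3]{Bh}, that result implies the part of Corollary~\ref{sc} concerning the full profinite group, with a better error term. It does not yield the pro-$2$ part or Theorem~\ref{main}, because a section of a quotient need not lift to $\pi_1(C)$. Indeed, Hoshi \cite{Ho} has shown that the pro-$p$ section conjecture is false in general. We make no use of \cite{OAI}.

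The obstruction coming from two-step nilpotent quotients was introduced by Ellenberg \cite{El}. For $\P^1\setminus\{0,1,\infty\}$ it is the Steinberg relation (see Wickelgren \cite{Wi1}), and our equations are a form of it for the complete curve $C$. Wickelgren \cite{Wi2} proved that these quotients detect the components of a real curve with a real point. Dogra \cite{Do} has developed explicit $2$-descents at this level for hyperelliptic curves with a rational Weierstrass point. Our results concern only curves without rational points, and we do not determine how often the abelianization of $\Delta(C)$ would already give an obstruction.

The plan of the paper is as follows. In Section~\ref{construct} we construct $\alpha$ and derive its quadratic equations. In Section~\ref{local} we bound the number of possibilities for $\alpha$ over $\Q_p$, first for odd $p$ and then for $p=2$. In Section~\ref{count} we turn such local bounds into bounds on the density of curves with a nilpotent section. Theorem~\ref{main} is proved in Section~\ref{proofs}, and Theorem~\ref{each} in Section~\ref{fixed}.

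\section{Construction of a square class associated to a nilpotent section}\label{construct}

Let $k$ be a field of characteristic zero. We call a binary form $f$ of even degree $n\geq6$ over $k$ {\it nondegenerate} if $f_0\Disc(f)\neq0$. For such an $f$, let $K=k[x]/(f(x,1))=k[\theta]$, let $\theta_1,\ldots,\theta_n$ be the roots of $f(x,1)$, and set
$$H_f(k)=\{\alpha\in K^\times/K^{\times2}:N(\alpha)\in f_0k^{\times2}\}.$$
We write $\alpha_i$ for the image of $\alpha\in K$ under $\theta\mapsto\theta_i$. Let $J$ be the Jacobian of $C$, and let $T=\Delta(C)^{\rm ab}$ be its $2$-adic Tate module. Cohomology of profinite groups is continuous cohomology. We will use the standard fact that $H^1(k,T)$ is finite when $k$ is a finite extension of $\Q_p$ with $p$ odd.

\subsection{Lifting to the cone}

The expression $x-\theta y$ is a function on the smooth surface
$$\tC=\{(x,y,z)\neq(0,0,0):z^2=f(x,y)\},$$
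which is the complement of the zero section in the pullback of $\mathcal O_{\P^1}(-1)$ to $C$. We therefore begin by lifting sections to $\tC$. For sections of the full fundamental group, such lifting problems are studied in \cite{BES}, and reciprocity is used in a similar way in \cite{St2}.

\begin{lemma}\label{lift}
If $k=\Q$, then every nilpotent section $s$ of $C$ lifts to a nilpotent section of $\tC$.
\end{lemma}

\begin{proof}
By the homotopy sequence, $\Delta(\tC)\to\Delta(C)$ is surjective, and its kernel is the image of $\Delta({\mathbb G}_m)=\Z_2(1)$.

Let $\mathcal L$ be a symmetric ample line bundle on $J$, and let $\widetilde J$ be the complement of the zero section in $\mathcal L^{-2}$. The topological fundamental group of $\widetilde J$ is a central extension of $\Z^{2g}$ by $\Z$. Hence $\Delta(\widetilde J)$ is an extension of $T$ by $\Z_2(1)$.

Let $\iota$ be the hyperelliptic involution. For $a\geq0$, define $j_a:C\to J$ by $j_a(P)=2^a[P-\iota P]$. Since $j_a\iota=-j_a$, we have $j_a^*\mathcal L^2\cong j_a^*\mathcal L\otimes\iota^*j_a^*\mathcal L$, which is the pullback of $\mathcal O_{\P^1}(N_a)$ for some $N_a>0$. So $j_a$ is covered by a morphism $\tC\to\widetilde J$ that induces multiplication by $N_a$ on $\Z_2(1)$. It follows that $\Z_2(1)$ injects into $\Delta(\tC)$. The obstruction to lifting $s$ is therefore a class $o\in H^2(\Q,\Z_2(1))$, and $N_ao$ is the obstruction to lifting $j_a\circ s$ to $\Pi(\widetilde J)$.

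Let $p$ be odd. Since $H^1(\Q_p,T)$ is finite, for large $a$ the section $j_a\circ s$ is conjugate over $\Q_p$ to the section given by the origin of $J$. That section lifts, so $o$ is torsion in $H^2(\Q_p,\Z_2(1))\cong\Z_2$, and hence zero there. Also $H^2(\R,\Z_2(1))=0$. Thus, for every $i$, the image of $o$ in $\Br(\Q)[2^i]$ is trivial at all places other than $2$, and so is trivial by reciprocity. The transition maps between the groups $H^1(\Q,\mu_{2^i})$ are surjective, so $H^2(\Q,\Z_2(1))=\varprojlim\Br(\Q)[2^i]$. Hence $o=0$.
\end{proof}

We return to a general field $k$. Let $\mu_2^n$ denote the Galois module ${\rm Res}_{K/k}\,\mu_2$. The function $x-\theta y$ on $\tC_K$ has even order along every divisor, so it defines a class
$$\xi\in H^1(\tC_K,\mu_2)=H^1(\pi_1(\tC),\mu_2^n).$$
The geometric fundamental group acts trivially on $\mu_2^n$. Hence $\xi$ is inflated from the quotient $\Pi^{\rm ab}(\tC)$ of $\Pi(\tC)$ obtained by abelianizing $\Delta(\tC)$. For a nilpotent section $\ts$ of $\tC$, we may therefore define
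$$\alpha(\ts)=\ts^*\xi\in H^1(k,\mu_2^n)=K^\times/K^{\times2}.$$
Since $N(x-\theta y)=z^2/f_0$, we have $\alpha(\ts)\in H_f(k)$. If $\ts$ comes from a point $(x_0,y_0,z_0)$ with $z_0\neq0$, then $\alpha(\ts)=x_0-\theta y_0$.

All the functions $x-\theta_iy$ are homogeneous of degree one, so $\xi$ sends $\Z_2(1)$ into the diagonal $\mu_2\subset\mu_2^n$. It thus induces an equivariant homomorphism $T\to\mu_2^n/\mu_2$. Two nilpotent sections $\ts,\ts'$ of $\tC$ have a difference class in $H^1(k,T)$, and the image of this class in $H^1(k,\mu_2^n/\mu_2)$ is
\begin{equation}\label{compare}
\alpha(\ts)/\alpha(\ts')\ \in\ K^\times/K^{\times2}k^\times\ \subset\ H^1(k,\mu_2^n/\mu_2).
\end{equation}

\subsection{The quadratic equations}

By an {\it even graph} we mean a $G_k$-stable set $\Gamma$ of ordered pairs $(i,j)$ of distinct indices, such that each index $i$ occurs in an even number $d_i$ of the pairs. Let $K_\Gamma$ be the \'etale $k$-algebra corresponding to the $G_k$-set $\Gamma$. The two projections give maps $K\to K_\Gamma$, which we write as $\alpha\mapsto\alpha'$ and $\alpha\mapsto\alpha''$. Put $\delta=\theta''-\theta'$, and define
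$$b_\Gamma(\alpha)=\Cor_{K_\Gamma/k}\,(\delta\alpha',-\delta\alpha'')\in\Br(k)[2],$$
where $(\ ,\ )$ is the quaternion symbol, written additively.

The norm of $\alpha'\alpha''$ is the square of $\prod_i\alpha_i^{d_i/2}\in k$. The identity $(cu,cv)=(u,v)+(c,-uv)$ and the projection formula therefore give
\begin{equation}\label{scale}
b_\Gamma(c\alpha)=b_\Gamma(\alpha)\qquad(c\in k^\times).
\end{equation}

\begin{proposition}\label{relations}
If $\ts$ is a nilpotent section of $\tC$, then $b_\Gamma(\alpha(\ts))=0$ for every even graph $\Gamma$.
\end{proposition}

\begin{proof}
The formula defining $b_\Gamma$, with $\xi$ in place of $\alpha$ and the cup product in place of the symbol, gives a class $b_\Gamma(\xi)\in H^2(\Pi^{\rm ab}(\tC),\mu_2)$. Its pullback by $\ts$ is $b_\Gamma(\alpha(\ts))$.

We first compute the image of this class in \'etale cohomology. We have
$$\frac{x/y-\theta'}{\delta}+\frac{x/y-\theta''}{-\delta}=1.$$
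By the Steinberg relation, and by (\ref{scale}) over the field $k(x,y)$, it follows that $b_\Gamma(x-\theta y)=0$ in $\Br(k(x,y))$. Let $Y\subset{\mathbb A}^2$ be the open set $f\neq0$. Since $\Pic Y=0$, the group $H^2(Y,\mu_2)$ injects into $\Br(k(x,y))$. Pulling back from $Y$, we see that $b_\Gamma(\xi)$ vanishes on the open set $z\neq0$ of $\tC$.

By purity, the image of $b_\Gamma(\xi)$ in $H^2(\tC,\mu_2)$ is then a sum of cycle classes of components of the divisor $z=0$. Such a component $D$ corresponds to an irreducible factor $h$ of $f$, and $2D={\rm div}(h)$. Hence the class of $D$ in $\Pic\tC$ comes from $H^1(\tC,\mu_2)$. The composite
$$H^1(\tC,\mu_2)\to\Pic\tC\to H^2(\tC,\mu_2)$$
is the boundary map $\partial$ of the sequence $1\to\mu_2\to\mu_4\to\mu_2\to1$. So there is a class $\eta\in H^1(\tC,\mu_2)=H^1(\Pi^{\rm ab}(\tC),\mu_2)$ such that
$$\gamma=b_\Gamma(\xi)-\partial\eta\in H^2(\Pi^{\rm ab}(\tC),\mu_2)$$
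vanishes in $H^2(\tC,\mu_2)$. It then vanishes in the subgroup $H^2(\pi_1(\tC),\mu_2)$.

By the five-term exact sequence, $\gamma$ is the transgression of a conjugation-invariant homomorphism $\chi$ from $\ker(\pi_1(\tC)\to\Pi^{\rm ab}(\tC))$ to $\mu_2$. The quotient of the geometric fundamental group by $\ker\chi$ is a central extension of an abelian pro-$2$ group by a group of order at most $2$. It is thus a quotient of $\Delta(\tC)$. So $\gamma$ is also a transgression for the extension $\Pi(\tC)\to\Pi^{\rm ab}(\tC)$, and therefore vanishes in $H^2(\Pi(\tC),\mu_2)$.

Pulling back by $\ts$ now gives $b_\Gamma(\alpha(\ts))=\partial(\ts^*\eta)$. This is zero, because $H^1(k,\mu_4)\to H^1(k,\mu_2)$ is surjective by Kummer theory.
\end{proof}

\section{Square classes over local fields}\label{local}

In this section $f$ is a nondegenerate form over $\Z_p$. As $f$ varies in a small ball, the algebras $K$ may be identified with one fixed algebra in which $\theta$ varies analytically. The sets $H_f(\Q_p)$ and the functions $b_\Gamma$ are then independent of $f$. In this sense, the subsets $A_p(f)\subset H_f(\Q_p)$ defined below are {\it locally constant} in $f$.

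\subsection{Classes over $\Q_p$ for odd $p$}

\begin{lemma}\label{node}
Let $p$ be odd, and let $k$ be the maximal unramified extension of $\Q_p$. Suppose that $f$ is nonzero modulo $p$, and that the roots of its reduction in $\P^1$ are simple except for at most one double root. As $\ts$ ranges over the nilpotent sections of $\tC$ over finite unramified extensions of $\Q_p$, the image of $\alpha(\ts)$ in $H_f(k)/k^\times$ takes at most two values. It takes only one value if $p^2\nmid\Disc(f)$.
\end{lemma}

\begin{proof}
The difference of two such sections is torsion in the finitely generated $\Z_2$-module $H^1(k,T)$, since it comes from a finite extension of $\Q_p$. By (\ref{compare}), it suffices to show that the torsion subgroup of $H^1(k,T)$ is cyclic, and is trivial if $p^2\nmid\Disc(f)$. We have
$$\dim_{\F_2}H^1(k,T)[2]=\dim_{\F_2}J[2](k)-{\rm rank}\,H^0(k,T).$$
If $p\nmid\Disc(f)$, the rank on the right is $2g$. Otherwise the reduction of $C$ is irreducible with one node, and the rank is $2g-1$. If moreover $p^2\nmid\Disc(f)$, then $G_k$ acts on the roots of $f$ through a transposition, so $J[2](k)$ has dimension $2g-1$.
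\end{proof}

Let $\mathcal O$ be the maximal order of $K$, and let $I_f=\mathcal O+\theta\mathcal O$.

\begin{proposition}\label{unram}
Suppose that $p$ is odd and $p^2\nmid\Disc(f)$. If $\alpha=\alpha(\ts)$ for a nilpotent section $\ts$ of $\tC$ over $\Q_p$, then one of the fractional ideals $\alpha I_f^{n-3}$ and $p\alpha I_f^{n-3}$ is a square.
\end{proposition}

\begin{proof}
The condition on the discriminant implies the hypothesis of Lemma~\ref{node}. Over some finite unramified extension there is a point $(x_0,1,z_0)$ of $\tC$ with $x_0$ integral and $z_0$ a unit. At each prime of $K$, the valuation of $x_0-\theta$ is $\min\{0,v(\theta)\}=v(I_f)$. By Lemma~\ref{node}, one of $\alpha$ and $p\alpha$ has these same valuations modulo $2$. Since $n-2$ is even, the result follows.
\end{proof}

The next case is needed only for Theorem~\ref{each}. We say that $f$ is {\it split nodal} at the odd prime $p$ if $f_0$ is a unit, all $\theta_i$ lie in $\Z_p$, $v(\theta_1-\theta_2)=1$, and all other differences of distinct roots are units. For such an $f$, let $A_p(f)$ be the set of $\alpha\in H_f(\Q_p)$ at which every $b_\Gamma$ vanishes, and for which $\{i:v(\alpha_i)\mbox{ is odd}\}$ is either empty or $\{1,2\}$.

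\begin{proposition}\label{split}
Suppose that $f$ is split nodal at $p$. If $\ts$ is a nilpotent section of $\tC$ over $\Q_p$, then $\alpha(\ts)$ or $p\alpha(\ts)$ lies in $A_p(f)$. Moreover $|A_p(f)|\leq2^{n-2}+8$.
\end{proposition}

\begin{proof}
Both patterns of valuations occur for points $(x_0,1,z_0)$ over unramified extensions. The first occurs when $x_0$ is integral and $z_0$ is a unit, and the second when $v(x_0-\theta_1)=v(x_0-\theta_2)=1$. The first assertion now follows from Lemma~\ref{node}, Proposition~\ref{relations} and (\ref{scale}).

Every directed triangle is an even graph. If all the $\alpha_i$ are units, then the triangle on $1,2,3$ gives $(\theta_2-\theta_1,\alpha_1\alpha_2)=0$, so $\alpha_1\alpha_2$ is a square. Together with the condition on the norm, this leaves $2^{n-2}$ classes. For the other pattern, the triangle on $1,i,n$ shows that $(\theta_1-\theta_i)(\theta_1-\theta_n)\alpha_i\alpha_n$ is a square whenever $3\leq i<n$. So $\alpha$ is determined by $\alpha_1,\alpha_2,\alpha_n$, and there are at most $8$ classes.
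\end{proof}

\subsection{Some linear operators over $\F_2$}\label{ops}

Over $\Q_2$, the equations $b_\Gamma=0$ will be governed by the following operators. Dimensions are over $\F_2$, and $\E$ denotes the uniform average over a finite set.

Let $P\in\F_2[x]$ be irreducible of degree $m$. Let $F_P=\F_2[x]/(P)$, let $t=t_P$ be the class of $x$, and let $\sigma$ be the Frobenius automorphism of $F_P$. Set $M=\lfloor(m-1)/2\rfloor$. For $1\leq k\leq M$ and $a\in F_P$, define
$$L_ka=\frac{a+\sigma^ka}{t+\sigma^kt}+\frac{a+\sigma^{-k}a}{t+\sigma^{-k}t}.$$
The operator $L_k$ is self-adjoint for the trace form, since
$$\Tr(uL_ka)=\Tr\frac{(u+\sigma^ku)(a+\sigma^ka)}{t+\sigma^kt}.$$
For $\lambda\in\F_2^M$, put $L_\lambda=\sum\lambda_kL_k$ and $\Lambda_\lambda=\sum\lambda_k(\sigma^k+\sigma^{-k})$. Directly from the definition we have
\begin{equation}\label{disp}
L_\lambda(ta)+tL_\lambda a=\Lambda_\lambda a.
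\end{equation}
Let $N_\lambda=\ker L_\lambda$, and write
$$e(\lambda)=\dim(N_\lambda\cap\ker\Lambda_\lambda),\qquad c(\lambda)=m-\dim(N_\lambda+tN_\lambda).$$
By (\ref{disp}), an element $a'\in N_\lambda$ satisfies $ta'\in N_\lambda$ exactly when $\Lambda_\lambda a'=0$. So the map $(a,a')\mapsto a+ta'$ on $N_\lambda\times N_\lambda$ has a kernel of dimension $e(\lambda)$, and
\begin{equation}\label{half}
2\dim N_\lambda=m+e(\lambda)-c(\lambda).
\end{equation}

For $a\in F_P$, let $S_P(a)$ be the span of $L_1a,\ldots,L_Ma$, and let $w_P(a)=1/|S_P(a)|$. For a random $\lambda$, the element $L_\lambda a$ takes each value in $S_P(a)$ with probability $w_P(a)$. Define
$$\beta(P)=\E_\lambda\,2^{e(\lambda)/2}\geq1.$$
Then (\ref{half}) gives
\begin{equation}\label{one}
\E_a\,w_P(a)=\E_\lambda\,2^{\dim N_\lambda-m}\leq2^{-m/2}\beta(P).
\end{equation}
The loss $\beta(P)$ is small on average:

\begin{proposition}\label{beta}
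We have $\displaystyle\sum_{\deg P\leq n}2^{-\deg P}\log\beta(P)=O(\log n)$.
\end{proposition}
The proof is postponed to \S\ref{betaproof}.

We next bring in a second irreducible polynomial $Q\neq P$, of degree $m'\geq m$. Define a linear map $E_{PQ}:F_Q\to F_P$ by
$$E_{PQ}\,b=\sum_\tau\frac{\tau(b)}{t_P+\tau(t_Q)},$$
where $\tau$ runs over the embeddings of $F_Q$ in an algebraic closure of $F_P$. After extension of scalars to $\bar\F_2$, this map is given by an $m\times m'$ Cauchy matrix with distinct nodes. Hence it is surjective. It also satisfies
\begin{equation}\label{cauchy}
E_{PQ}(t_Qb)+t_PE_{PQ}\,b=\Tr b\in\F_2.
\end{equation}

\begin{lemma}\label{two}
For any $D,u\in F_P$, we have
$$\E_{a\in F_P,\,b\in F_Q}\Bigl[w_P(a)\,w_Q(b)\,{\bf 1}\bigl(Da+E_{PQ}b+u\in S_P(a)\bigr)\Bigr]\leq2^{2-m/6}\cdot2^{-(m+m')/2}\beta(Q).$$
\end{lemma}

\begin{proof}
We use $\lambda$ to index the operators on $F_P$, and $\lambda'$ those on $F_Q$. The left side is the probability, over $\lambda,\lambda',a,b$, that $L_{\lambda'}b=0$ and $(L_\lambda+D)a+E_{PQ}b=u$.

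Fix $\lambda'$, and put $e=e(\lambda')$, $c=c(\lambda')$ and $U=E_{PQ}N_{\lambda'}$. By (\ref{half}), the first equation holds with probability $2^{(e-c-m')/2}$. By (\ref{cauchy}), the surjection $E_{PQ}$ maps the subspace $N_{\lambda'}+t_QN_{\lambda'}$, of codimension $c$, into $U+t_PU+\F_2$. Hence $2\dim U+1\geq m-c$, and so
$$|U^\perp|\leq2^{(m+c+1)/2}.$$

Given $\lambda$ and the first equation, the second holds with probability at most
$$\frac1{|\im(L_\lambda+D)+U|}=2^{-m}\,\#\{v\in U^\perp:L_\lambda v=Dv\},$$
because $L_\lambda+D$ is self-adjoint. The average of this over $\lambda$ is at most $2^{-m}\sum_{v\in U^\perp}w_P(v)$.

Let $\kappa=\lfloor m/6\rfloor$. Then $w_P(v)$ is at most the probability that $L_\lambda v=0$ for a random $\lambda$ supported on $\{1,\ldots,\kappa\}$. If such a $\lambda$ is nonzero, then $\sigma^\kappa L_\lambda v$ is a nonzero polynomial in $v$ of degree at most $2^{2\kappa}$, so $|N_\lambda|\leq2^{2\kappa}$. (This degree bound is familiar from the theory of rank-metric codes.) Therefore
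$$\sum_{v\in U^\perp}w_P(v)\leq2^{-\kappa}|U^\perp|+2^{2\kappa}\leq4\cdot2^{m/3+c/2}.$$
For our fixed $\lambda'$, the two equations thus hold with probability at most $4\cdot2^{e/2-m'/2-2m/3}$. Averaging over $\lambda'$ gives the lemma.
\end{proof}

\subsection{Classes over $\Q_2$}

Let $A_2(f)$ be the set of $\alpha\in H_f(\Q_2)$ such that $b_\Gamma(\alpha)=0$ for every even graph $\Gamma$. By Proposition~\ref{relations}, it contains the class of every nilpotent section of $\tC$ over $\Q_2$.

For a nonzero binary form $\bar f$ of degree $n$ over $\F_2$, let $\PP$ be the set of irreducible polynomials that divide $\bar f(x,1)$ exactly once. Put $r=|\PP|$ and $d=n-\sum_{P\in\PP}\deg P$.

\begin{proposition}\label{dyadic}
Suppose that $\PP$ contains at least $2\ell$ polynomials whose degrees are even and at least $m_0$. Then the average of $|A_2(f)|$, over the forms $f$ over $\Z_2$ that reduce to $\bar f$, is at most
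$$2^{n/2+3d+2r}\bigl(2^{-\ell(\ell-1)/2}+2^{\ell+2-m_0/6}\bigr)\prod_{P\in\PP}\beta(P).$$
\end{proposition}

\begin{proof}
By Hensel's lemma, $K=K'\times\prod_{P\in\PP}K_P$, where $K_P$ is the unramified extension of $\Q_2$ with residue field $F_P$. The algebra $K'$ has degree $d$, so it has at most $2^{3d}$ square classes. We impose no condition on this factor. The fields $K_P$ do not depend on the lift $f$, and the component $\theta_P$ of $\theta$ is the root of $f(x,1)$ that lifts $t_P$.

Fix one lift $f^0$, with roots $\theta_P^0$. For $f=f^0+2h$ we have $\theta_P\equiv\theta_P^0+2u_P\pmod4$, where
$$u_P=\bar h(t_P,1)\Big/\frac{\partial\bar f}{\partial x}(t_P,1).$$
By the Chinese remainder theorem, $u=(u_P)$ is uniformly distributed in $F=\prod_{P\in\PP}F_P$.

A square class in $K_P$ is represented by $2^{\nu_P}(1+2a_P)$, with $\nu_P\in\{0,1\}$ and $a_P$ integral. It determines $\nu_P$ and the residue of $a_P$, which we also denote by $a_P$. Each pair $(\nu,a)\in\{0,1\}^r\times F$ comes from exactly $2^r$ square classes in $\prod K_P$. We fix one such class $\alpha$, and bound the probability over $f$ that it satisfies the equations.

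By hypothesis, we can choose $P_1,\ldots,P_\ell\in\PP$, depending only on $\nu$, that have the same value of $\nu_P$ and have even degrees $m_0\leq\deg P_1\leq\cdots\leq\deg P_\ell$. Write $t_i\in\bar\F_2$ for the reduction of a root $\theta_i$ belonging to one of the $K_P$, and $a_i,u_i$ for the corresponding conjugates of $a_P,u_P$. We use two kinds of even graph:
\begin{itemize}
\item[(i)] for $P\in\PP$ and $1\leq k<\frac12\deg P$, the pairs $(i,j)$ with $P(t_i)=0$ and $t_j=t_i^{2^k}$;
\item[(ii)] for $1\leq q<q'\leq\ell$, the pairs $(i,j)$ with $P_q(t_i)=P_{q'}(t_j)=0$.
\end{itemize}
On each of these graphs $\nu$ is constant, so by (\ref{scale}) we may ignore the factors $2^{\nu_P}$ when evaluating $b_\Gamma(\alpha)$.

We identify the $2$-torsion in the Brauer group of a $2$-adic field with $\F_2$, so that corestriction is the identity. In an unramified extension of $\Q_2$, the Hilbert symbol of two units is given by the classical formula
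$$(1+2v,\,1+2v')=\Tr(\bar v\bar v'),$$
where the trace is from the residue field to $\F_2$. Passing from $f^0$ to $f$ multiplies $\theta_j-\theta_i$ by $1+2v_{ij}$, where $\bar v_{ij}=(u_i+u_j)/(t_i+t_j)$. By the identity used to prove (\ref{scale}), the symbol belonging to $(i,j)$ changes by $(1+2v_{ij},\alpha_i\alpha_j)=\Tr(\bar v_{ij}(a_i+a_j))$. Summing over the Galois orbits in $\Gamma$, we find that $b_\Gamma(\alpha)$ changes by
$$\sum_{(i,j)\in\Gamma}\frac{(u_i+u_j)(a_i+a_j)}{t_i+t_j}=\Tr_{F/\F_2}(u\cdot L_\Gamma a).$$
Here $L_\Gamma a\in F$ is the element whose $i$th conjugate is $\sum_j(a_i+a_j)/(t_i+t_j)$, summed over the neighbours $j$ of $i$ in either direction.

The equations are thus affine-linear in $u$. The probability that they all hold is at most $1/|S(a)|$, where $S(a)\subset F$ is the span of the $L_\Gamma a$ over the graphs (i) and (ii).

The graphs (i) contribute the subspace $S_0(a)=\bigoplus_PS_P(a_P)$. If the $\ell(\ell-1)/2$ vectors coming from (ii) are independent modulo $S_0(a)$, then
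$$1/|S(a)|=2^{-\ell(\ell-1)/2}\prod_Pw_P(a_P).$$
If they are not, take a nontrivial relation, and let $P=P_q$ be the first polynomial that occurs in it. The $P$-component of the relation reads
\begin{equation}\label{event}
Da_P+\sum_{Q\in\mathcal Q}E_{PQ}\,a_Q\in S_P(a_P),
\end{equation}
where $\mathcal Q$ is a nonempty subset of $\{P_{q+1},\ldots,P_\ell\}$ and $D=\sum_{Q\in\mathcal Q}E_{PQ}1$. There are fewer than $2^\ell$ pairs $(P,\mathcal Q)$, and in all cases $1/|S(a)|\leq\prod_Pw_P(a_P)$.

To bound the contribution of one event (\ref{event}), choose $Q\in\mathcal Q$. Apply Lemma~\ref{two} to the average over $a_P$ and $a_Q$ with the other components fixed, and then apply (\ref{one}) to those components. Adding the contribution of the independent case, which is bounded by (\ref{one}), we obtain
$$\E_{a\in F}\,\frac1{|S(a)|}\leq\bigl(2^{-\ell(\ell-1)/2}+2^{\ell+2-m_0/6}\bigr)\,2^{-(n-d)/2}\prod_{P\in\PP}\beta(P).$$
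Finally we multiply by $|F|=2^{n-d}$, by $2^{2r}$ for the choice of $\nu$ and of the class above $(\nu,a)$, and by $2^{3d}$ for the factor $K'$.
\end{proof}

\subsection{Proof of Proposition~\ref{beta}}\label{betaproof}

If $m\leq2$ then $\beta(P)\leq2$, so let $m\geq3$. Let $\beta_m$ be the average of $\beta(P)$ over the irreducible $P$ of degree $m$. We compute it in the fixed field $\F_{2^m}$, letting $t$ range over the elements of degree $m$. There are at least $2^{m-1}$ of these.

Let $\Psi_k\in\F_2[Z]$ be the polynomial with $\Psi_k(\zeta+\zeta^{-1})=\zeta^k+\zeta^{-k}$. For $k\geq1$, it has degree $k$ and is divisible by $Z$. Thus $\lambda\mapsto\Psi_\lambda=\sum\lambda_k\Psi_k$ identifies $\F_2^M$ with the multiples of $Z$ of degree at most $M$. The degree of $\Psi_\lambda$ is the largest index in the support of $\lambda$, and $\Lambda_\lambda=\Psi_\lambda(\sigma+\sigma^{-1})$. Put
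$$\Phi_m=\Psi_{M+1}\quad(m\mbox{ even}),\qquad\Phi_m=\Psi_{M+1}+\Psi_M\quad(m\mbox{ odd}).$$
Then $\Phi_m(\sigma+\sigma^{-1})=0$, and every root of $\Phi_m$ has the form $\zeta+\zeta^{-1}$ with $\zeta^m=1$.

Let $h$ be a divisor of $\Phi_m$ that is divisible by $Z$, and let $\delta=\deg h$. Let $F_h$ be the kernel of $h(\sigma+\sigma^{-1})$. It is the set of roots in $\F_{2^m}$ of a polynomial of degree $4^\delta$, so $|F_h|\leq4^\delta$. Let $W_h$ be the space of $\lambda$ with $h\mid\Psi_\lambda$, which has index $2^{\delta-1}$ in $\F_2^M$. If $\gcd(\Psi_\lambda,\Phi_m)=h$, then $\ker\Lambda_\lambda=F_h$. Sorting the $\lambda$ by this greatest common divisor and using Cauchy--Schwarz, we get
\begin{equation}\label{cs}
\beta_m\leq\sum_h2^{1-\delta}\Bigl(\sum_{a\in F_h}\ \Pr_{t,\ \lambda\in W_h}[L_\lambda a=0]\Bigr)^{1/2}.
\end{equation}

Fix $h$, and put $s=\lfloor(M+1-\delta)/2\rfloor$. We claim that for $a\notin\F_2$,
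\begin{equation}\label{claim}
\Pr_{t,\ \lambda\in W_h}[L_\lambda a=0]\leq2^{-\lfloor s/2\rfloor}+2^{2-2s}.
\end{equation}
We may assume $s\geq1$. Let $\kappa=\delta+s-1$, and let $W\subset W_h$ be the $s$-dimensional subspace of elements supported on $\{1,\ldots,\kappa\}$. The equation is linear in $\lambda$, so the probability does not decrease if we replace $W_h$ by $W$.

Let $d_a\geq2$ be the degree of $a$ over $\F_2$, and let $W'\subset W$ consist of the elements supported on multiples of $d_a$. The largest index in the support of a nonzero element of $W'$ is a multiple of $d_a$ among the $s$ integers $\delta,\ldots,\kappa$. Hence $\dim W'\leq\lceil s/2\rceil$. This accounts for the first term in (\ref{claim}).

Now fix $\lambda\in W\setminus W'$, and substitute $t=\tau^{2^\kappa}$. Then $L_\lambda a$ is the value at $\tau$ of the rational function
$$\sum_{k=1}^{\kappa}\lambda_k\left(\frac{a+\sigma^ka}{(\tau+\tau^{2^k})^{2^\kappa}}+\frac{a+\sigma^{-k}a}{(\tau+\tau^{2^k})^{2^{\kappa-k}}}\right).$$
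This function is not zero. Indeed, let $k$ be the largest index in the support of $\lambda$ that is not divisible by $d_a$. At a point of degree $k$ over $\F_2$, only the two terms with this index have a pole, and the two poles have different orders. The degrees of the denominators add up to less than $2^{2\kappa+2}$, so the function has fewer than $2^{2\kappa+2}$ zeros. Since $m\geq2M+1\geq2\delta+4s-1$, the probability over $t$ that $L_\lambda a=0$ is at most $2^{2\kappa+3-m}\leq2^{2-2s}$. This proves (\ref{claim}).

The inner sum in (\ref{cs}) is therefore at most $2+O(4^\delta2^{-(M+1-\delta)/4})$. As $M+1-\delta=\deg(\Phi_m/h)$, we obtain
$$\beta_m\ll\sum_{h\mid\Phi_m}\bigl(2^{-\deg h}+2^{-\deg(\Phi_m/h)/8}\bigr)\ll\prod_{\pi\mid\Phi_m}\bigl(1-2^{-\deg\pi/8}\bigr)^{-1},$$
where $\pi$ runs over the irreducible factors of $\Phi_m$. There are at most $2^m/m$ irreducible polynomials of degree $m$, so concavity of the logarithm gives
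$$\sum_{\deg P\leq n}2^{-\deg P}\log\beta(P)\ll\log n+\sum_{3\leq m\leq n}\frac1m\sum_{\pi\mid\Phi_m}2^{-\deg\pi/8}.$$
An irreducible $\pi$ of degree $j$ has a root $\zeta+\zeta^{-1}$ with $\zeta\in\F_{4^j}^\times$, and it divides $\Phi_m$ only if the order of $\zeta$ divides $m$. The double sum is thus at most
$$(1+\log n)\sum_{j\geq1}2^{-j/8}\sum_{\zeta\in\F_{4^j}^\times}\frac1{{\rm ord}(\zeta)}.$$
The innermost sum is at most the number of divisors of $4^j-1$, which is $O(2^{j/16})$. So the sum over $j$ converges, and Proposition~\ref{beta} follows.

\section{Counting curves of bounded height with a nilpotent section}\label{count}

Let $V$ be the space of pairs $v=(A,B)$ of symmetric $n\times n$ matrices. The group $G=\SL_n^\pm$ of matrices of determinant $\pm1$ acts on $V$ by simultaneous congruence, and preserves the binary form $f_v=(-1)^{n/2}\det(Ax-By)$. We give measure $1$ to $V(\Z_p)$ and to the space of binary forms over $\Z_p$. We need two results about this representation.

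\begin{theorem}[Wood \cite{Wo}; see {\cite[Thms.~6 and~7]{Bh}}]\label{wood}
Let $f$ be a nondegenerate form over $k$. The $G(k)$-orbits of elements $v\in V(k)$ with $f_v=f$ are in bijection with $H_f(k)$, compatibly with field extension. If $k=\Q_p$, the form $f$ is integral, $p^2\nmid\Disc(f)$, and $\alpha I_f^{n-3}$ is the square of a fractional ideal, then the orbit corresponding to $\alpha$ meets $V(\Z_p)$.
\end{theorem}

The orbit of $\alpha$ is obtained by applying two linear functionals on $K$, which depend algebraically on $f$, to the products $\omega_i\omega_j/\alpha$. Here $\omega_1,\ldots,\omega_n$ is any basis of $K$ whose determinant, relative to the standard basis of the order attached to $f$, has square $N(\alpha)/f_0^{n-3}$. In the last assertion of the theorem this order is maximal. One takes a $\Z_p$-basis of the square root of $\alpha I_f^{n-3}$, and scales one vector by a unit to meet the condition on the determinant.

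\begin{theorem}[Bhargava {\cite[Thms.~9 and~17, Prop.~16, \S4.4]{Bh}}]\label{orbits}
There is a power $\JJ$ of $2$, depending only on $n$, with the following properties.
\begin{itemize}
\item[{\rm(a)}] Let $\mathcal B$ be a ball of nondegenerate forms over $\Z_p$, and let $v:\mathcal B\to V(\Q_p)$ be an analytic map with $f_{v(f)}=f$. Then the map $G(\Z_p)\times\mathcal B\to V(\Q_p)$, $(\gamma,f)\mapsto\gamma\cdot v(f)$, has Jacobian of absolute value $|\JJ|_p$. Here $G(\Z_p)$ carries its standard measure, of total mass at most~$2$.
\item[{\rm(b)}] Let $W_p\subset V(\Q_p)$ be compact open $G(\Z_p)$-stable sets, equal to $V(\Z_p)$ for almost all $p$. Consider the $v\in V(\Q)$ that lie in every $W_p$ and for which $f_v$ is irreducible, has height less than $X$, and has exactly $2m$ real roots. The number of $G(\Z)$-orbits of such $v$ is at most
$$\Bigl(\frac{\lceil2^{2m-1}\rceil}{2^{n/2+m-1}}\,\JJ\,\zeta(2)\cdots\zeta(n)\,\varrho_m\prod_p\Vol(W_p)+o(1)\Bigr)(2X)^{n+1},$$
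where $\varrho_m$ is the proportion of real forms of height less than $1$ having exactly $2m$ real roots.
\end{itemize}
\end{theorem}

These statements are given in \cite{Bh} for integral elements. The versions above follow on multiplying $v$ by a fixed integer, since $f_v$ has degree $n$ in $v$ and $\dim V=n(n+1)$.

\begin{proposition}\label{mass}
Let $\Sigma$ be a finite set of primes containing $2$. For each $p\in\Sigma$, let $U_p$ be a compact open set of nondegenerate forms over $\Z_p$. For $f\in U_p$, let $A_p(f)\subset H_f(\Q_p)$ be locally constant in $f$ and stable under $\Z_p^\times$. Assume that $A_p(f)$ contains $\alpha(\ts)$ or $p\alpha(\ts)$ for every nilpotent section $\ts$ of $\tC$ over $\Q_p$. Put $c_p=2^{1-n}$ if every form in $U_p$ splits into linear factors over $\Q_p$, and $c_p=2$ otherwise.

Consider the integral forms $f$ that lie in $U_p$ for all $p\in\Sigma$, satisfy $p^2\nmid\Disc(f)$ for all $p\notin\Sigma$, and have at most $\rho$ real roots. Those for which $C$ has a nilpotent section have upper density, among all integral forms, at most
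$$6\cdot2^{(\rho-n)/2}\prod_{p\in\Sigma}c_p\int_{U_p}|A_p(f)|\,df.$$
\end{proposition}

\begin{proof}
For $p\in\Sigma$, divide $U_p$ into finitely many small balls $\mathcal B$ on which $A_p(f)$ is constant. For each $\mathcal B$ and each $\alpha\in A_p(f)$, the construction following Theorem~\ref{wood} gives an analytic map $v_\alpha:\mathcal B\to V(\Q_p)$ with $v_\alpha(f)$ in the orbit of $\alpha$. Indeed, we may keep a basis of $K$ fixed except for one vector, which we rescale analytically. If the forms in $U_p$ split, we take the basis to consist of multiples of the primitive idempotents. Then $v_\alpha(f)$ is a pair of diagonal matrices, and so is fixed by $2^n$ elements of $G(\Z_p)$.

Let $W_p$ be the union of the sets $G(\Z_p)v_\alpha(\mathcal B)$. By Theorem~\ref{orbits}(a), it is compact and open, and
$$\Vol(W_p)\leq|\JJ|_p\,c_p\int_{U_p}|A_p(f)|\,df.$$
For $p\notin\Sigma$, let $W_p=V(\Z_p)$.

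Now let $f$ be one of the forms to be counted. We may assume that $f$ is irreducible, since the reducible forms have density zero. By Lemma~\ref{lift}, its section lifts to $\tC$ and gives a class $\alpha\in H_f(\Q)$. The ideal $\alpha I_f^{n-3}$ is a square at almost all primes. By Proposition~\ref{unram} and our assumption on $A_p(f)$, we may multiply $\alpha$ by a squarefree integer so that it lies in $A_p(f)$ for all $p\in\Sigma$, and so that $\alpha I_f^{n-3}$ is a square at all $p\notin\Sigma$.

Let $v\in V(\Q)$ lie in the orbit of this class. Its $G(\Q_p)$-orbit meets $W_p$ for every $p$, by construction if $p\in\Sigma$ and by Theorem~\ref{wood} otherwise. By strong approximation for $\SL_n$, the finite adelic points of $G$ form the set $G(\widehat\Z)\SL_n(\Q)$. Hence some $G(\Q)$-translate of $v$ lies in every $W_p$.

Distinct forms give distinct $G(\Z)$-orbits, so we may apply Theorem~\ref{orbits}(b) and sum over $2m\leq\rho$. The fraction appearing there is at most $2^{1+(\rho-n)/2}$, and $\zeta(2)\cdots\zeta(n)<3$. Finally $\JJ\prod_{p\in\Sigma}|\JJ|_p=1$, because $2\in\Sigma$.
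\end{proof}

To control the condition at the primes outside $\Sigma$, we use the squarefree sieve of Bhargava, Shankar and Wang \cite[Thms.~1 and~5, and the remark on local conditions after Thm.~6]{BSW}. Fix $n\geq5$, and impose congruence conditions at the primes of a finite set $\Sigma\ni2$, and possibly the condition $f_0>0$. Among the forms satisfying these conditions, those with $p^2\nmid\Disc(f)$ for all $p\notin\Sigma$ have relative density
\begin{equation}\label{sqfree}
\prod_{p\notin\Sigma}\Bigl(1-\frac1p\Bigr)^2\Bigl(1+\frac1p\Bigr)\Bigl(1+\frac1p-\frac1{p^2}\Bigr)\ \geq\ \prod_{p\notin\Sigma}\Bigl(1-\frac3{p^2}\Bigr).
\end{equation}

\section{Proofs of the main results}\label{proofs}

Let $n$ be large, and set
$$L=\log n,\qquad R=L^{3/2},\qquad\ell=\lfloor L/20\rfloor,\qquad\Sigma=\{p:p\leq L^{1/4}\}.$$
Densities are computed for fixed $n$, and all implied constants are absolute. We first check that each of the following conditions fails only on a set of forms of density, or $p$-adic measure, $O(L^{-1/4})$.

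\begin{itemize}
\item[(1)] {\it The form $f$ has at most $R$ real roots.} Kac \cite{Kac} proved that a polynomial of degree $n$ with independent coefficients uniform on $[-1,1]$ has $(2/\pi+o(1))L$ real roots on average. The claim follows from Markov's inequality.

\item[(2)] {\it We have $p^2\nmid\Disc(f)$ for all $p\notin\Sigma$.} This follows from (\ref{sqfree}).

\item[(3)] {\it For every odd $p\in\Sigma$, the form $f$ has at most $R$ irreducible factors over $\Q_p$.} After division by its content, $f$ reduces to a uniformly distributed nonzero form over $\F_p$. Such a form is divisible by a given form of degree $j$ with probability at most $p^{-j}$. It therefore has $O(L)$ irreducible factors on average, counted with multiplicity, and this number bounds the number of factors over $\Q_p$. The total measure of the exceptions is $O(|\Sigma|L/R)=O(L^{-1/4})$.

\item[(4)] {\it The reduction $\bar f$ modulo $2$ is nonzero, and each of $r$, $d$ and $\sum_{P\in\PP}\log_2\beta(P)$ is at most $R$.} The divisibility bound in (3) shows that $r$ has mean $O(L)$ and that $d$ has mean $O(1)$. The last quantity has mean $O(L)$ by Proposition~\ref{beta}. We again apply Markov's inequality.

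\item[(5)] {\it The set $\PP$ contains at least $2\ell$ polynomials of even degree between $n^{1/4}$ and $n^{1/2}$.} For $P$ of degree $m$ in this range, the event $P\in\PP$ has probability $2^{-m}-4^{-m}$. These events are pairwise independent, since $4n^{1/2}\leq n$. The number of such $P$ thus has mean $(1/8+o(1))L$, and its variance is at most its mean. As $2\ell\leq L/10$, Chebyshev's inequality applies.
\end{itemize}

For odd $p\in\Sigma$, let $U_p$ be a compact open set of nondegenerate forms having at most $R$ factors over $\Q_p$. Let $U_2$ be a compact open set of nondegenerate forms satisfying (4) and (5). Since these conditions are open and the degenerate forms have measure zero, we may choose each $U_p$ to omit measure at most $1/n$ of the forms satisfying them. Then the integral forms that satisfy (1) and (2) and lie in every $U_p$ have lower density $1-O(L^{-1/4})$.

We apply Proposition~\ref{mass} to these forms, with $\rho=R$. For odd $p\in\Sigma$ we take $A_p(f)=H_f(\Q_p)$, which has at most $4^R$ elements. For $p=2$, Proposition~\ref{dyadic} gives
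$$\int_{U_2}|A_2(f)|\,df\leq2^{n/2+6R}\bigl(2^{-\ell(\ell-1)/2}+2^{\ell+2-n^{1/4}/6}\bigr)=2^{n/2-L^2/800+O(R)}.$$
The forms under consideration for which $C$ has a nilpotent section therefore have upper density at most
$$6\cdot2^{(R-n)/2}\cdot(2\cdot4^R)^{|\Sigma|}\cdot2^{n/2-L^2/800+O(R)}\leq2^{-L^2/800+O(L^{7/4})}.$$
This is $O(L^{-1/4})$. Adding the forms that were excluded, we conclude that the curves of genus $g$ with a nilpotent section have upper density $O((\log g)^{-1/4})$. This proves Theorem~\ref{main}.

A curve with no nilpotent section has no rational points, and no sections of either its full or its geometrically pro-$2$ fundamental group. This gives Corollary~\ref{sc}. A locally soluble curve has a nilpotent section over every completion, and the density of such curves is bounded below independently of $g$. This gives Corollary~\ref{hasse}.

\section{Individual genera}\label{fixed}

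We now fix $g\geq2$ and prove Theorem~\ref{each}. Here the saving comes from odd primes of bad reduction.

By Weil's bound there is a $p_0\geq n$ with the following property. If $p>p_0$, and $\bar f$ is a nonzero form of degree $n$ over $\F_p$ whose roots are simple except for at most one double root, then $\bar f$ takes a nonzero square value. Every curve (\ref{curve}) with such a reduction has a $\Q_p$-point.

For $p\leq p_0$, let $U_p$ be a small ball of nondegenerate forms whose leading coefficients are squares, and let $A_p(f)=H_f(\Q_p)$. Choose $N$ further primes $p>p_0$. For each of them, let $U_p$ be the nonempty compact open set of split nodal forms, and let $A_p(f)$ be as in Proposition~\ref{split}. Let $\Sigma$ consist of all these primes.

Let $\mathcal F$ be the set of integral forms with $f_0>0$ that lie in $U_p$ for all $p\in\Sigma$ and satisfy $p^2\nmid\Disc(f)$ for all $p\notin\Sigma$. Every curve in $\mathcal F$ is locally soluble. By (\ref{sqfree}), the density of $\mathcal F$ is at least
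$$\frac12\prod_{p>2}\Bigl(1-\frac3{p^2}\Bigr)\prod_{p\in\Sigma}\Vol(U_p).$$
At each of the $N$ chosen primes, Proposition~\ref{split} gives
$$c_p|A_p(f)|\leq2^{1-n}(2^{n-2}+8)\leq\tfrac34,$$
since $n\geq6$. By Proposition~\ref{mass} with $\rho=n$, the curves in $\mathcal F$ that have a nilpotent section have upper density at most
$$c\,\bigl(\tfrac34\bigr)^N\prod_{p\in\Sigma}\Vol(U_p),$$
where $c$ depends on $n$ and $p_0$ but not on $N$. For large $N$, this is less than half the density of $\mathcal F$. The remaining curves in $\mathcal F$ have positive lower density, are locally soluble, and have no nilpotent section. This proves Theorem~\ref{each}.

\end{document}
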